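# Moment matching, Poincaré inequalities and minimax estimation of an arbitrary functional

Claude

*Autonomous unpublished manuscript*

**Abstract.** The minimax risk for estimating an arbitrary functional $T(\theta)$ from $Y\sim N(\theta,\sigma^2I_n)$ is characterized by moment matching. Consider pairs of priors that satisfy a Poincaré inequality after Gaussian smoothing and whose cumulant tensors nearly agree up to order $\log n$. It is shown that the largest separation of $T$ between two such priors gives the minimax error, up to a power of $\log n$ in the noise level. No smoothness, symmetry or additivity of $T$ is assumed.

The lower bound rests on a two-sided comparison, for priors with dependent coordinates, between the total variation distance of two normal mixtures and the distance between their cumulants. The upper bound rests on a localization theorem, by which repeated sample splitting makes any finitely supported prior nearly isoperimetric. For a polynomial functional of degree $d$ on a symmetric convex set, the first $d$ cumulants are shown to suffice.

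## 1. Introduction

The minimax theory of linear functionals in Gaussian noise is summarized by one formula. Over a convex parameter space the minimax error is equivalent to a modulus of continuity, the largest change of the functional between two parameters at distance $\sigma$. See Donoho and Liu (1991) and Donoho (1994). For quadratic functionals two points no longer suffice, and a point has to be compared with a prior whose covariance is too small to be detected. See Bickel and Ritov (1988) and Cai and Low (2005).

Nonsmooth functionals require two nondegenerate priors with many equal moments. This idea appears in Lepski, Nemirovski and Spokoiny (1999). Cai and Low (2011) combined it with best polynomial approximation and Hermite polynomials to find the sharp minimax risk for $n^{-1}\sum|\theta_i|$ with bounded means. The method has since settled the estimation of entropy [Jiao et al. (2015), Wu and Yang (2016)] and of $L_r$ norms [Han, Jiao and Mukherjee (2020)]. These functionals are built from sums over coordinates, and the priors are products. For such separable functionals Polyanskiy and Wu (2019) give a general theory.

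Most functionals are not separable. Examples are a general norm, the distance to a set and the value of an optimization problem. For these it is not clear that matching moments makes two priors hard to distinguish. Nor is it clear that moment matching is the only source of difficulty. We show here that both statements hold for every functional, once the priors are required to satisfy an isoperimetric condition.

Let $Y=\theta+\sigma Z$, where $Z\sim N(0,I_n)$, $n\ge2$ and $\theta$ lies in a Borel set $\Theta\subset\mathbb R^n$. Let $T:\Theta\to\mathbb R$ be Borel. Estimators may be randomized. Define
$$
R(\sigma)=\inf_{\hat T}\sup_{\theta\in\Theta}\{E_\theta(\hat T-T(\theta))^2\}^{1/2}.
$$
Let $r(\sigma)$ be the infimum of those $r\ge0$ for which some $\hat T$ satisfies $P_\theta(|\hat T-T(\theta)|>r)\le1/4$ for all $\theta\in\Theta$.

Call a prior $\mu$ **$s$-regular** if, for $\theta\sim\mu$ and all smooth $f$,
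$$
\operatorname{Var}f(\theta+sZ)\le2s^2E|\nabla f(\theta+sZ)|^2. \tag{1}
$$
A regular prior may be discrete and its coordinates may be dependent. It has exponential moments near the origin. Write $\kappa_j(\mu)$ for its $j$th cumulant tensor and $\|\cdot\|$ for the Hilbert–Schmidt norm. Two priors are **$(s,K)$-matched** if both are $s$-regular and
$$
\|\kappa_j(\mu_1)-\kappa_j(\mu_0)\|\le j!\,s^j,\qquad 1\le j\le K. \tag{2}
$$
We allow $K=\infty$. The **moment modulus** of $T$ is
$$
\omega_K(s)=\sup\Big\{\Big|\int T\,d\mu_1-\int T\,d\mu_0\Big|:\ \mu_0,\mu_1\text{ are }(s,K)\text{-matched priors on }\Theta\Big\},
$$
where $T$ is required to be integrable under both priors. Similarly, let $\omega_K^*(s)$ be the supremum of those $\Delta\ge0$ for which some $(s,K)$-matched pair on $\Theta$ has $\mu_0(T\le t)=\mu_1(T\ge t+\Delta)=1$ for some $t$.

Throughout, $L=\lceil\log n\rceil+1$, and $c,C$ are positive universal constants.

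**Theorem 1.** *Let $T$ be any functional.*

(i) *If $\Theta$ is convex, then*
$$
\frac16\,\omega_L\Big(\frac{\sigma}{70\sqrt L}\Big)\le R(\sigma)\le C\,\omega_L(CL^2\sigma).
$$

(ii) *For every $\Theta$,*
$$
\frac12\,\omega_L^*\Big(\frac{\sigma}{70\sqrt L}\Big)\le r(\sigma)\le\frac12\,\omega_L^*(CL^{3/2}\sigma).
$$

The constraint $j=1$ in (2) is that of the linear theory, and $j=2$ is that of the quadratic theory. The constraints up to logarithmic order are those used for the $\ell_1$ norm. The theorem says that, up to logarithms, no functional requires any further kind of lower bound. If $T$ is a norm on $\Theta=\mathbb R^n$, then $\omega_L(s)=s\,\omega_L(1)$. The number $\sigma\omega_L(1)$ therefore gives the minimax error for every norm up to a power of $\log n$.

Section 2 compares two normal mixtures and proves the lower bounds. Section 3 proves the localization theorem and the upper bounds. Section 4 treats polynomial functionals, and Section 5 evaluates the modulus for a family of nonseparable norms. Related work and the limits of the results are discussed in Section 6. The technical lemmas are proved in Section 7.

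## 2. General lower bound

Write $\gamma_v=N(0,vI_n)$. For random vectors and tensors, $\|\cdot\|_2$ denotes the root mean square of the Hilbert–Schmidt norm. We first record how regular priors can be produced.

**Lemma 1.** *A prior is $s$-regular if its Poincaré constant is at most $s^2$, or if its support has diameter at most $s$. An $s$-regular prior is $s'$-regular for $s'\ge s$. Products of $s$-regular priors are $s$-regular. The image of an $s$-regular prior under a linear map of operator norm at most $\lambda$ is $\lambda s$-regular.*

### 2.1. Hermite polynomials and polynomial approximation

Let $\phi$ be the standard normal density on $\mathbb R^n$. Define the Hermite tensors by $\nabla^j\phi=(-1)^jH_j\phi$, so that $E\langle A,H_j(Z)\rangle^2=j!\|A\|^2$ for symmetric $A$. Put $G(x)=Eg(x+\sqrt\tau Z)$, and define $\tilde G$ from $\tilde g$ in the same way. For square integrable $g$ and $\tilde g$,
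$$
\nabla^jG(x)=\tau^{-j/2}E[g(x+\sqrt\tau Z)H_j(Z)],\qquad
E[(g\tilde g)(x+\sqrt\tau Z)]=\sum_{j\ge0}\frac{\tau^j}{j!}\langle\nabla^jG(x),\nabla^j\tilde G(x)\rangle. \tag{3}
$$
If $u$ is a polynomial of degree at most $k$ and $Y=\theta+\sqrt vZ$, the Hermite expansion given $\theta$ yields
$$
\|\nabla^iu(Y)\|_2\le(k/v)^{i/2}\|u(Y)\|_2. \tag{4}
$$
We also use Gaussian hypercontractivity: $(Ep(Z)^4)^{1/2}\le3^kEp(Z)^2$ when $p$ has degree at most $k$.

Let $X$ be a random vector with all moments and let $A$ be a symmetric $j$-tensor. There is a polynomial $p_A$ with $\nabla^jp_A=A$ and $E\nabla^ip_A(X)=0$ for $i<j$, obtained by choosing the lower order terms successively. It is the *Appell polynomial* of $A$ with respect to $X$.

For regular priors $\mu_0,\mu_1$ with moment generating functions $M_0,M_1$, define symmetric tensors $d_j$ by
$$
M_1(t)/M_0(t)=\sum_{j\ge0}\langle d_j,t^{\otimes j}\rangle .
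$$

**Lemma 2.** *Let $E_b$ denote expectation under $\mu_b*\gamma_v$. For every polynomial $g$,*
$$
E_1g=\sum_{j\ge0}\langle d_j,E_0\nabla^jg\rangle. \tag{5}
$$
*If (2) holds, then $\|d_j\|\le(2s)^j$ for $j\le K$. Conversely, if $\|d_j\|\le\lambda^j$ for all $j$, then (2) holds for all $j$ with $s=2\lambda$.*

The next lemma replaces the one-dimensional expansions that are available for product priors. It shows that under a regular prior every posterior mean is exponentially close to a polynomial, in any dimension.

**Lemma 3.** *Let $\theta\sim\mu$ be $s$-regular and let $Y=\theta+\sqrt vZ$ with $v>s^2$. Suppose that $\alpha=s\{2(k+1)/(v-s^2)\}^{1/2}\le1/2$. For every $h\in L^2(\mu)$ there is a polynomial $p$ of degree at most $k$ with*
$$
\|E[h(\theta)\mid Y]-p(Y)\|_2\le(2\alpha)^{k+1}\operatorname{sd}(h(\theta)).
$$

### 2.2. The distance between two normal mixtures

**Theorem 2.** (i) *Let $\mu_0,\mu_1$ be $(s,K)$-matched, $2\le K<\infty$. If $\sigma\ge25\sqrt K\,n^{1/K}s$, then*
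$$
\mathrm{TV}(\mu_0*\gamma_{\sigma^2},\mu_1*\gamma_{\sigma^2})\le7\sqrt K\,s/\sigma .
$$

(ii) *If $\mu_0,\mu_1$ are $s$-regular and $\mathrm{TV}(\mu_0*\gamma_{s^2},\mu_1*\gamma_{s^2})\le1/2$, then they are $(12s,\infty)$-matched.*

For part (i) we compare the score functions of the two mixtures. Each score is close to a polynomial whose coefficients depend only on low order moments. The comparison is then integrated over the noise variance.

*Proof of* (i). Fix $v\ge\sigma^2$. Put $k=\lfloor K/2\rfloor$ and $\beta=s\sqrt{K/v}$, so that $\beta\le n^{-1/K}/25$. Let $q_b$ be the density of $\mu_b*\gamma_v$, and write $\|\cdot\|_{q_b}$ for the norm of $L^2(q_b)$. The score is
$$
\rho_b(y)=\nabla\log q_b(y)=\frac{E_b[\theta\mid Y=y]-y}{v}=-\frac{E_b[Z\mid Y=y]}{\sqrt v}.
$$
Let $\psi_b$ be its projection in $L^2(q_b)$ onto the polynomial vector fields of degree at most $k$.

By (1), each coordinate of $\theta$ has variance at most $s^2$. Apply Lemma 3 to each coordinate, noting that $k\ge1$, $\alpha\le2\beta$ and $K/2\le k+1\le K$. This gives
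$$
\|\rho_b-\psi_b\|_{q_b}\le\sqrt n\,(4\beta)^{k+1}\frac sv\le3^{-3k/2}\,\frac sv. \tag{6}
$$

We next bound $u=\psi_1-\psi_0$. The Leibniz rule and (4) give
$$
\|E_0\nabla^j|u|^2\|\le(2\sqrt{k/v})^j\|u\|_{q_0}^2 .
$$
The polynomial $|u|^2$ has degree at most $K$. By Lemma 2,
$$
\big|\|u\|_{q_1}^2-\|u\|_{q_0}^2\big|\le\sum_{j\ge1}(4\beta)^j\|u\|_{q_0}^2,
\qquad\text{so}\qquad\|u\|_{q_0}\le\sqrt2\,\|u\|_{q_1}. \tag{7}
$$

Integration by parts gives $E_b\langle u,\psi_b\rangle=E_b\langle u,\rho_b\rangle=-E_b\operatorname{div}u$. Hence the polynomial $g=\operatorname{div}u+\langle u,\psi_0\rangle$, of degree at most $2k$, satisfies
$$
E_0g=0,\qquad E_1g=-\|u\|_{q_1}^2. \tag{8}
$$
Write $g=g_1+g_2$, where
$$
g_1=\operatorname{div}u+\langle u,\rho_0\rangle,\qquad g_2=\langle u,\psi_0-\rho_0\rangle .
$$
Under $\mu_0$, the variable $g_1(Y)$ is the conditional expectation given $Y$ of $\operatorname{div}u(Y)-\langle u(Y),Z\rangle/\sqrt v$. Apply, conditionally on $\theta$, the Gaussian identity
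$$
E(\operatorname{div}w(Z)-\langle w(Z),Z\rangle)^2=E|w(Z)|^2+E\operatorname{tr}\{(\nabla w(Z))^2\}.
$$
Together with (4) it gives $\|g_1\|_{q_0}\le\sqrt{K/v}\,\|u\|_{q_0}$.

Let $1\le j\le2k$ and let $A$ be a symmetric $j$-tensor of norm one. Use the Cauchy–Schwarz inequality, hypercontractivity given $\theta$ for each coordinate of $u$, and (6). This gives
$$
E_0|g_2(Y)\langle A,H_j(Z)\rangle|\le\|\rho_0-\psi_0\|_{q_0}\,3^{(k+j)/2}\sqrt{j!}\,\|u\|_{q_0}\le\frac sv\sqrt{j!}\,\|u\|_{q_0}.
$$
Since $s\le\sqrt v$ and $j!\le K^{j-1}$, the first identity in (3) now yields
$$
\|E_0\nabla^jg\|\le2(K/v)^{j/2}v^{-1/2}\|u\|_{q_0}.
$$
Insert this in (5) and use (7) and (8):
$$
\|u\|_{q_1}^2\le\frac2{\sqrt v}\sum_{j\ge1}(2\beta)^j\|u\|_{q_0}\le\frac{7\beta}{\sqrt v}\|u\|_{q_1}.
$$
Thus $\|u\|_{q_1}\le7s\sqrt K/v$. With (6) and the triangle inequality we obtain
$$
\int\min(q_0,q_1)\,|\rho_1-\rho_0|^2\le81s^2K/v^2. \tag{9}
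$$

Let $B$ be a fair bit, let $\theta\sim\mu_B$, and consider the mutual information $J(v)=I(B;\theta+\sqrt vZ)$. It tends to zero as $v\to\infty$. De Bruijn's identity, applied to $q_0$, $q_1$ and their average, gives
$$
-J'(v)=\frac14\int\frac{q_0q_1}{q_0+q_1}|\rho_1-\rho_0|^2 .
$$
By (9), $J(\sigma^2)\le81s^2K/(4\sigma^2)$. Pinsker's inequality gives $\mathrm{TV}^2\le2J(\sigma^2)$, and (i) follows.

*Proof of* (ii). If $\mathrm{TV}(Q_0,Q_1)\le1/2$, the measure $\min(Q_0,Q_1)$ has mass at least $1/2$. The triangle inequality in its $L^2$ space gives
$$
|E_1f-E_0f|\le\sqrt2\,(\operatorname{sd}_0f+\operatorname{sd}_1f). \tag{10}
$$
Take $Q_b=\mu_b*\gamma_{s^2}$ and $\lambda=\sqrt2s$. Let $p$ be the Appell polynomial, with respect to $Q_0$, of a symmetric $j$-tensor $A$ of norm one, $j\ge1$. Iterating (1) gives $\operatorname{sd}_0p\le\lambda^j$.

By (5), $E_1p=\langle d_j,A\rangle$ and $\|E_1\nabla^ip\|\le\|d_{j-i}\|$. Under $Q_1$, inequality (1) therefore gives
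$$
\|\nabla^ip\|_2\le\|d_{j-i}\|+\lambda\|\nabla^{i+1}p\|_2,
\qquad\text{so}\qquad
\operatorname{sd}_1p\le\sum_{i=1}^j\lambda^i\|d_{j-i}\| .
$$
Since $d_0=1$, (10) yields $\|d_j\|\le3\sum_{i=1}^j\lambda^i\|d_{j-i}\|$. By induction, $\|d_j\|\le(4\lambda)^j\le(6s)^j$. Lemmas 1 and 2 complete the proof. ∎

### 2.3. Minimax lower bounds

**Corollary 1.** *Let $\Theta$ and $T$ be arbitrary, $2\le K<\infty$, and $s=\sigma/(25\sqrt K\,n^{1/K})$. Then $R(\sigma)\ge\omega_K(s)/6$ and $r(\sigma)\ge\omega_K^*(s)/2$.*

*Proof.* By Theorem 2, an $(s,K)$-matched pair gives marginal laws at total variation distance at most $7/25$. The two error probabilities of any test then add up to more than $1/2$. This proves the second bound.

For the first, let $f(Y)$ have maximal mean squared error $R^2$. By convexity of the loss we may take $f$ nonrandomized. Under either prior write $X=\theta+sZ'$ and $Y=X+\sqrt\tau Z''$, with $\tau=\sigma^2-s^2$. Put $F(x)=Ef(x+\sqrt\tau Z'')$. By (1) and (3),
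$$
\operatorname{Var}F(X)\le2s^2E|\nabla F(X)|^2\le\frac{2s^2}\tau E\operatorname{Var}(f(Y)\mid X).
$$
Also $E\operatorname{Var}(f(Y)\mid X)\le E\operatorname{Var}(f(Y)\mid\theta)\le R^2$. Hence $\operatorname{Var}f(Y)\le2R^2$ under both priors, and (10) gives $|E_1f-E_0f|\le4R$. Each average bias is at most $R$ in absolute value, so $|\int T\,d\mu_1-\int T\,d\mu_0|\le6R$. ∎

Since $n^{1/L}\le e$ and $25e<70$, the choice $K=L$ gives both lower bounds in Theorem 1.

## 3. General upper bound

A least favorable prior need not be regular. It may consist of many clusters that the data partly identify. We shall reveal enough information about $\theta$ to remove the clusters. This information is computed from the data, so it cannot reveal $T(\theta)$ when $T$ is hard to estimate.

### 3.1. Localization of a prior

Let $X$ be a square integrable random vector and let $W$ take finitely many values. Define
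$$
D_{a,v}(X\mid W)=\sup_V\big\{I(V;X+\sqrt vZ\mid W)-a\,I(V;X\mid W)\big\}.
$$
The supremum is over finitely valued $V$ jointly distributed with $(X,W)$. Here and below, $Z$ is independent of all other variables. When $D_{a,v}$ is small, a new observation recovers little more than a fraction $a$ of the information in any feature of $X$. The next lemma relates this to regularity.

**Lemma 4.** *If $\theta$ takes finitely many values, there is a finitely valued $U$ such that $I(U;\theta+sZ)\ge\frac12I(U;\theta)$ and every conditional law of $\theta$ given $U$ is $s$-regular.*

We also need the following stability property.

**Lemma 5.** *For jointly distributed $X,X',V,W$ as above, $v\ge0$ and $h>0$,*
$$
I(V;X+\sqrt{v+h}\,Z\mid W)\le I(V;X'+\sqrt vZ\mid W)+\frac{E|X-X'|^2}{2h}.
$$

Taking $X'=0$ and $v=0$ shows in particular that the suprema $D$ are finite at positive noise levels.

**Theorem 3.** *Let $\theta$ have a finitely supported prior and let $0<\varepsilon<1$. Put $J=\lceil\log_2(n/\varepsilon)\rceil$ and $s^2=48J^2(J+1)\sigma^2/\varepsilon$. There is a finitely valued randomized statistic $W$ of one observation with noise level $\sigma$ such that*
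$$
D_{\varepsilon,s^2}(\theta\mid W)\le\varepsilon .
$$

*Proof.* Set
$$
\delta=\frac\varepsilon{2J},\qquad h=\frac{s^2}{6J},\qquad t=\frac{h\delta}4=(J+1)\sigma^2,\qquad
a_j=\frac\varepsilon2+j\delta,\qquad v_j=\frac{s^2}2+3jh .
$$
By sufficiency, the observation can be split into $\xi_j=\theta+\sqrt t\,G_j$, $0\le j\le J$, with independent standard normal $G_j$. We construct randomized statistics $W_j$ of $\xi_0,\dots,\xi_j$ such that
$$
D_{a_j,v_j}(\theta\mid W_j)\le n2^{-j}. \tag{11}
$$
The case $j=J$ is the theorem.

Let $W_0$ be a support point of the prior nearest to $\xi_0$. Then $E|\theta-W_0|^2\le4nt$. Lemma 5 with $X'=W_0$ bounds the left side of (11) by $4nt/s^2\le n$.

Suppose that (11) holds for some $j<J$. Abbreviate $W=W_j$, $a=a_j$, $v=v_j$, $b=n2^{-j}$, $\xi=\xi_{j+1}$ and $G=G_{j+1}$.

*Step 1: passing from $\theta$ to $\xi$.* Let $U$ be any finitely valued randomized function of $(\xi,W)$. Then
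$$
I(U;\theta\mid W)+I(U;\xi\mid\theta,W)=I(U;\xi\mid W). \tag{12}
$$
Talagrand's (1996) inequality states that the squared quadratic transport distance from a law $Q$ to $\gamma_1$ is at most $2\,\mathrm{KL}(Q\|\gamma_1)$. Apply it to the conditional laws of $G$ given $(\theta,W,U)$. We obtain a standard normal vector $G'$, independent of $(\theta,W,U)$, with
$$
E|G-G'|^2\le2I(U;\xi\mid\theta,W). \tag{13}
$$
Use Lemma 5 with $X=\xi$ and $X'=\theta+\sqrt tG'$, and then remove the independent noise $G'$ by data processing. Since $t/h\le a$, (11) and (12) give
$$
\begin{aligned}
I(U;\xi+\sqrt{v+h}\,Z\mid W)&\le I(U;\theta+\sqrt vZ\mid W)+\frac thI(U;\xi\mid\theta,W)\\
&\le b+a\,I(U;\xi\mid W).
\end{aligned}\tag{14}
$$

*Step 2: localizing $\xi$.* Choose $U$ whose value in the supremum $D_{a+\delta,v+h}(\xi\mid W)$ is nonnegative and within $b/4$ of the supremum. Put $W'=(W,U)$. Nonnegativity and (14) give the first inequality below. The chain rule and near optimality give the second:
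$$
I(U;\xi\mid W)\le b/\delta,\qquad D_{a+\delta,v+h}(\xi\mid W')\le b/4. \tag{15}
$$
For this $U$, (12) and (13) show that $E|G-G'|^2\le2b/\delta$.

*Step 3: returning to $\theta$.* Let $V$ be finitely valued and jointly distributed with $(\theta,W')$. We may take it conditionally independent of $(G,G')$ given $(\theta,W')$. Then $G'$ is independent of $(\theta,W',V)$, and $I(V;\xi\mid W')\le I(V;\theta\mid W')$. Since $t\le h$, data processing, Lemma 5 and (15) give
$$
\begin{aligned}
I(V;\theta+\sqrt{v+3h}\,Z\mid W')
&\le I(V;\theta+\sqrt t\,G'+\sqrt{v+2h}\,Z\mid W')\\
&\le I(V;\xi+\sqrt{v+h}\,Z\mid W')+\frac{tb}{h\delta}\\
&\le(a+\delta)I(V;\theta\mid W')+\frac b4+\frac b4 .
\end{aligned}
$$
Thus (11) holds for $j+1$ with $W_{j+1}=W'$. ∎

### 3.2. The construction of two matched priors

**Theorem 4.** *Let $\Theta$ and $T$ be arbitrary and let $0\le r<r(\sigma)$. There are a number $t$ and finitely supported $(CL^{3/2}\sigma,\infty)$-matched priors on $\Theta$ with*
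$$
\mu_0(T\le t)=\mu_1(T>t+2r)=1 .
$$

*Proof.* We use the following form of the minimax theorem [Strasser (1985), Section 46]. Suppose that the model is dominated, the action space is compact metric, and the loss is bounded and lower semicontinuous in the action. Then the minimax risk is the supremum of the Bayes risks over finitely supported priors.

Apply it to the loss $1\{|x-T(\theta)|>r\}$, $x\in[-\infty,\infty]$. We obtain a finitely supported prior under which every estimator has error exceeding $r$ with probability at least $1/5$. Take $W$ and $s$ from Theorem 3 for this prior, with $\varepsilon=10^{-4}$. Then $s\le CL^{3/2}\sigma$.

For each value $w$, let $t_w$ be the smallest number with $P(T(\theta)\le t_w\mid W=w)\ge1/20$. Set $B=0$ if $T(\theta)\le t_W$, $B=1$ if $T(\theta)>t_W+2r$, and $B=2$ otherwise. The estimator $t_W+r$ fails only if $T(\theta)<t_W$ or $B=1$. Therefore
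$$
P(B=0\mid W)\ge1/20,\qquad P(B=1)\ge3/20. \tag{16}
$$

Apply Lemma 4 conditionally on $(W,B)$ to obtain $U$, and put $V=(B,U)$. Every conditional law $\mu_{w,v}$ of $\theta$ given $(W,V)$ is $s$-regular. With $x=I(U;\theta\mid W,B)$, Lemma 4 and Theorem 3 give
$$
x/2\le I(V;\theta+sZ\mid W)\le\varepsilon(\log3+x)+\varepsilon .
$$
Hence $x\le1$ and $I(V;\theta+sZ\mid W)\le4\varepsilon$.

Let $\mu_w$ be the law of $\theta$ given $W=w$. Call $(w,v)$ bad if
$$
\mathrm{TV}(\mu_{w,v}*\gamma_{s^2},\ \mu_w*\gamma_{s^2})>1/4 .
$$
By the inequalities of Pinsker and Markov, $P(\text{bad})\le32\varepsilon<3/400$.

Suppose that, for each $w$, either all outcomes with $B=0$ are bad or all outcomes with $B=1$ are bad. Then (16) gives $P(\text{bad}\mid W)\ge P(B=1\mid W)/20$, and so $P(\text{bad})\ge3/400$. This is a contradiction. Thus some $w$ has outcomes $v_0$ and $v_1$, with $B=0$ and $B=1$ respectively, neither of which is bad.

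The priors $\mu_{w,v_0}$ and $\mu_{w,v_1}$ have the required supports with $t=t_w$. They are $s$-regular, and their convolutions with $\gamma_{s^2}$ are within $1/2$ in total variation. By Theorem 2(ii) they are $(12s,\infty)$-matched. ∎

This proves the upper bound in Theorem 1(ii).

### 3.3. Squared error over a convex parameter space

*Proof of the upper bound in Theorem* 1(i). Let $m$ be the smallest odd integer with $m\ge16\log n$. Put $\omega=\omega_L(CL^{3/2}\sqrt m\,\sigma)$, with $C\ge1$ as in Theorem 4, and assume $\omega<\infty$. Then $r(\sqrt m\,\sigma)\le\omega/2$.

Fix $r>\omega/2$. Split $Y$ into $m$ independent observations with noise level $\sqrt m\,\sigma$. To each apply an estimator whose error exceeds $r$ with probability at most $1/4$. The median $\tilde T$ of the results has error exceeding $r$ with probability at most $e^{-m/8}$.

Choose a measurable $\hat\theta\in\Theta$ with $|\hat\theta-Y|\le\operatorname{dist}(Y,\Theta)+\sigma$. Then $|\hat\theta-\theta|\le\sigma(2|Z|+1)$. Point masses at distance at most $\sigma$ are $(\sigma,\infty)$-matched. Subdividing the segment from $\theta$ to $\hat\theta$ therefore gives
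$$
|T(\hat\theta)-T(\theta)|\le(2|Z|+2)\,\omega .
$$

Let $\hat T$ be the projection of $\tilde T$ onto the interval $T(\hat\theta)\pm8\sqrt n\,\omega$. This interval contains $T(\theta)$ when $|Z|\le3\sqrt n$, which fails with probability at most $e^{-2n}$. In all cases $|\hat T-T(\theta)|\le(8\sqrt n+2|Z|+2)\omega$. By the Cauchy–Schwarz inequality,
$$
E_\theta(\hat T-T(\theta))^2\le r^2+Cn\,\omega^2(e^{-m/16}+e^{-n})\le r^2+C\omega^2 .
$$
Let $r\downarrow\omega/2$ and note that $m\le CL$. ∎

**Remark 1.** Both upper bounds hold with any order $K$ in place of $L$ in the subscript of the modulus, since the priors of Theorem 4 are matched to all orders. For a norm on $\mathbb R^n$, Corollary 1 then gives
$$
\frac{c\,\sigma\,\omega_K(1)}{\sqrt K\,n^{1/K}}\le R(\sigma)\le CL^2\sigma\,\omega_K(1),\qquad 2\le K<\infty .
$$
Thus $K$ moments determine the exponent of $n$ in the minimax error to within $1/K$.

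## 4. Estimating polynomial functionals

For a polynomial on a symmetric convex set, the number of moments needed is its degree. When $d=1$, the quantity $\omega_d$ below is the classical modulus of continuity.

**Theorem 5.** *Let $\Theta=-\Theta$ be convex and let $T$ be a polynomial of degree at most $d$, $d\ge1$. There are constants depending only on $d$ such that*
$$
c_dL^{-4d^2}\omega_d(\sigma)\le R(\sigma)\le C_dL^{2d}\omega_d(\sigma).
$$

The proof cancels the cumulants of orders $d+1,\dots,K$ by adding independent copies with suitable weights.

**Lemma 6.** *Let $K\ge d$ and $\eta=(2K^3)^{-d}/(2d)$. There are numbers $p_1,\dots,p_K$ and, for each $y\in[-\eta,\eta]^d$, a vector $a(y)\in\mathbb R^K$ with $\sum_i|a_i(y)|\le1/2$ such that*
$$
\sum_ia_i(y)^j=p_j+y_j\quad(j\le d),\qquad\sum_ia_i(y)^j=p_j\quad(d<j\le K).
$$

*Proof of Theorem* 5. We use Chebyshev's bound: a polynomial of degree at most $d$ that is bounded by one on $[-1,1]$ is bounded by $(2\lambda)^d$ at any $\lambda\ge1$.

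Dilating a $(\lambda s,K)$-matched pair by a factor $t\in[-1/\lambda,1/\lambda]$ gives an $(s,K)$-matched pair on $\Theta$. The difference of the means of $T$ is a polynomial in $t$ of degree at most $d$. Hence
$$
\omega_K(\lambda s)\le(2\lambda)^d\omega_K(s). \tag{17}
$$
With Remark 1 this proves the upper bound.

For the lower bound take $K=\max(L,d)$. Let $\mu_0,\mu_1$ be $(s,d)$-matched, and write $\Delta_j=\kappa_j(\mu_1)-\kappa_j(\mu_0)$. Let $\theta_i\sim\mu_0$ and $\theta_i'\sim\mu_1$ be independent. For $x,y\in[-\eta/2,\eta/2]^d$ let $\mu_{x,y}$ be the law of
$$
\sum_{i=1}^Ka_i(x-y)\theta_i+\sum_{i=1}^Ka_i(y)\theta_i' .
$$
The absolute values of the weights add up to at most one. Thus $\mu_{x,y}$ is a prior on $\Theta$, and it is $s$-regular by Lemma 1. Its cumulants of orders $d+1,\dots,K$ do not depend on $(x,y)$. For $j\le d$,
$$
\kappa_j(\mu_{x,y})=(2p_j+x_j)\kappa_j(\mu_0)+(p_j+y_j)\Delta_j .
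$$
Therefore $\mu_{x,y}$ and $\mu_{x,y'}$ are $(s,K)$-matched.

The mean of $T$ is a polynomial of degree at most $d$ in the first $d$ cumulants. So
$$
F(x,y,y')=\int T\,d\mu_{x,y}-\int T\,d\mu_{x,y'}
$$
extends to a polynomial of degree at most $d$ on $\mathbb R^{3d}$. It is bounded by $\omega_K(s)$ on the cube $[-\eta/2,\eta/2]^{3d}$.

At the point $x_j=1-2p_j$, $y_j=1-p_j$, $y_j'=-p_j$, the polynomial $F$ equals $\int T\,d\mu_1-\int T\,d\mu_0$. Since $|p_j|\le1/2$, all coordinates of this point lie in $[-2,2]$. Chebyshev's bound on the line joining it to the origin gives
$$
\omega_d(s)\le(8/\eta)^d\omega_K(s)\le C_dK^{3d^2}\omega_K(s).
$$
Corollary 1 and (17) give $R(\sigma)\ge c_dK^{-d/2}\omega_K(\sigma)$, and the theorem follows. ∎

## 5. Estimating the $\ell_1$ norm in a redundant dictionary

We illustrate how the modulus is evaluated. Let $a_1,\dots,a_m$ be unit vectors with $\sum_ic_ia_ia_i^{\mathsf T}=I_n$ for some $c_i\ge0$. Consider
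$$
T(\theta)=\min\Big\{\sum_i|\beta_i|:\sum_i\beta_ia_i=\theta\Big\}=\max\{\langle\theta,x\rangle:|\langle a_i,x\rangle|\le1\text{ for all }i\}.
$$
This is the value of a linear program. For an orthonormal basis it is the $\ell_1$ norm.

**Corollary 2.** *On $\Theta=\mathbb R^n$, we have $c\,\sigma n(\log2m)^{-5}\le R(\sigma)\le\sigma n$.*

*Proof.* We have $T(Z)\le\sum_ic_i|\langle a_i,Z\rangle|$ and $\sum_ic_i=n$. Hence the estimator $T(Y)$ gives the upper bound.

Draw the $n$ columns of a matrix $A$ independently from the $a_i$, with probabilities $c_i/n$. The matrix Chernoff bound [Tropp (2015), Theorem 5.1.1] gives $E\|A\|_{\rm op}^2\le e-1+\log n$. Fix $A$ with $\|A\|_{\rm op}^2\le2+\log n$.

Let $g$ be a vector of independent fair signs. A fourth moment computation gives $(E|Ag|)^2\ge n/3$. Also
$$
E\max_i|\langle a_i,Ag\rangle|\le\|A\|_{\rm op}\sqrt{2\log2m},\qquad |\theta|^2\le T(\theta)\max_i|\langle a_i,\theta\rangle| .
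$$
By the Cauchy–Schwarz inequality, $ET(Ag)\ge n/\Lambda$ with $\Lambda=3\|A\|_{\rm op}\sqrt{2\log2m}$. If $\zeta$ has i.i.d. symmetric coordinates, Jensen's inequality given their signs yields
$$
(n/\Lambda)E|\zeta_1|\le ET(A\zeta)\le nE|\zeta_1|. \tag{18}
$$

Put $\delta=1/(2\Lambda L^2)$. For a polynomial $P$ of degree at most $L$, Markov's inequality gives $|P(\delta^2)-P(0)|\le2L^2\delta^2\max_{[0,1]}|P|$. By the Hahn–Banach theorem this functional is represented by a signed measure $\nu_+-\nu_-$ on $[0,1]$ whose two parts have equal mass $z\le L^2\delta^2$.

Under the first prior, let the law of $\zeta_1^2$ be proportional to $\nu_+$ plus a unit mass at $0$. Under the second, let it be proportional to $\nu_-$ plus a unit mass at $\delta^2$. The two laws of $A\zeta$ have equal moments up to order $L$, and they are $2\|A\|_{\rm op}$-regular by Lemma 1. By (18),
$$
\omega_L(2\|A\|_{\rm op})\ge\frac{n(\delta/\Lambda-z)}{1+z}\ge\frac n{8\Lambda^2L^2}.
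$$
Homogeneity and Theorem 1 finish the proof. ∎

## 6. Discussions

Donoho and Liu (1991) relate the estimation of a general functional to the testing of two composite hypotheses. The difficulty of that test is a total variation distance between two high-dimensional mixtures, which is rarely computable. Cai and Low (2011) control it for product priors by a Hermite expansion in one coordinate. Polyanskiy and Wu (2019) show by duality that a one-coordinate chi-square modulus is sharp for separable functionals. These are the closest antecedents of Theorem 1, which replaces the distance by conditions (1) and (2) for all functionals.

Nonseparable problems have otherwise been studied through worst-case bounds over smoothness classes, as in Koltchinskii and Zhilova (2021), or one at a time. Moment matching is used for the Wasserstein distance by Niles-Weed and Rigollet (2022), and for sketching Schatten norms by Yang (2026).

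Neither ingredient of the modulus can be omitted. Take $\Theta=[-1,1]^n$ and $\sigma=1$.

- The functional $|n^{-1}\sum\theta_i|$ can be estimated with error $n^{-1/2}$. Place the two priors of Lemma 1 in Cai and Low (2011) on the diagonal of the cube. They match $K$ moments exactly and give a gap of order $1/K$. So regularity is needed.
- The functional $\sum\theta_i^{K+1}$ has an unbiased Hermite estimator with error $O(\sqrt n)$. Product priors show that $\omega_K(s)\ge c_Kns^{K+1}$ for $s\le1$. So no fixed order serves all functionals, and the order $d$ in Theorem 5 cannot be lowered.

Theorem 2 is related to the large noise expansions of Chen and Niles-Weed (2022), in which the dimension and the priors are fixed. Hsieh et al. (2026) show that matching low order Gaussian moments defeats certain symmetric statistics after noise is added. Theorem 2 assumes regularity, and in return covers every test and a non-Gaussian null. Appell polynomials are a standard companion of Poincaré inequalities. For recent uses see Balasubramanian and Kasiviswanathan (2026) and Li and Zadik (2026).

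Theorem 3 is in the spirit of the decompositions of measures in Austin (2018), Eldan (2020) and El Alaoui and Montanari (2022). What is needed here is that the pieces are selected by noisy data and that all features of the parameter are controlled. The convex envelope argument in Lemma 4 comes from the theory of strong data processing inequalities. See Ahlswede and Gács (1976) and Anantharam et al. (2013).

The results have limits. Because of the logarithmic change of noise level, Theorem 1 does not recover exact logarithmic factors or the Bernstein constant. We do not know whether a constant change suffices. The upper bound uses the minimax theorem and does not give an efficient algorithm. Evaluating the modulus for a particular functional remains an extremal problem.

## 7. Proofs

*Proof of Lemma* 1. Poincaré constants are subadditive under convolution, and that of $\gamma_v$ is $v$. This gives the first sufficient condition and monotonicity in $s$. The statement on products is tensorization.

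Dilations are immediate, so it remains to consider a linear map with $\|A\|_{\rm op}\le1$. Then $A\theta+sZ$ has the law of $A(\theta+sZ')+s(I-AA^{\mathsf T})^{1/2}Z''$. Tensorization bounds the variance of $f$ by
$$
2s^2E|A^{\mathsf T}\nabla f|^2+s^2E|(I-AA^{\mathsf T})^{1/2}\nabla f|^2\le2s^2E|\nabla f|^2 .
$$

We next note that, with $X=\theta+sZ$, regularity follows from
$$
\operatorname{Var}E[g(\theta)\mid X]\le\tfrac12\operatorname{Var}g(\theta)\qquad\text{for all bounded }g. \tag{19}
$$
Indeed, passing to the adjoint gives $\operatorname{Var}E[f(X)\mid\theta]\le\frac12\operatorname{Var}f(X)$ for square integrable $f$. The Gaussian Poincaré inequality then gives
$$
\operatorname{Var}f(X)\le2E\operatorname{Var}(f(X)\mid\theta)\le2s^2E|\nabla f(X)|^2 .
$$
General $f$ follow by truncation.

Suppose that the support has diameter at most $s$. Any two conditional laws of $X$ are within $(2\pi)^{-1/2}<1/2$ in total variation. The operator $g\mapsto E[E[g\mid X]\mid\theta]$ therefore at least halves oscillations. It is self-adjoint, so by iteration and the spectral theorem its norm on centered functions is at most $1/2$. This is (19). ∎

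*Proof of Lemma* 2. For $g(y)=e^{\langle t,y\rangle}$ with small $t$, (5) is the definition of the $d_j$. Comparing Taylor coefficients in $t$ gives it for polynomials.

Put $e_j=\{\kappa_j(\mu_1)-\kappa_j(\mu_0)\}/j!$. The series with coefficients $d_j$ is the exponential of the series with coefficients $e_j$. Hence
$$
d_j=\sum_{l\ge1}\frac1{l!}\sum_{j_1+\dots+j_l=j}\operatorname{Sym}(e_{j_1}\otimes\dots\otimes e_{j_l}),
$$
where all $j_i\ge1$. The inverse formula has the same form, with $(-1)^{l-1}/l$ in place of $1/l!$. There are $2^{j-1}$ compositions of $j$, and symmetrization does not increase the Hilbert–Schmidt norm. Both bounds follow. ∎

*Proof of Lemma* 3. Put $\tau=v-s^2$, $X=\theta+sZ'$ and $Y=X+\sqrt\tau Z''$. Let $g(Y)$ have norm one and be orthogonal to all polynomials of degree at most $k$. Put $G(x)=Eg(x+\sqrt\tau Z'')$. Since $E[h(\theta)g(Y)]=\operatorname{Cov}(h(\theta),G(X))$, it suffices to show that $\operatorname{sd}G(X)\le(2\alpha)^{k+1}$.

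Define $G_j=(\tau^j/j!)^{1/2}\nabla^jG(X)$ and
$$
a_j=\|EG_j\|,\qquad b_j=\|G_j\|_2,\qquad c_j=\|G_j-EG_j\|_2 .
$$
By (3), $\sum_jb_j^2=1$. Applying (1) to each entry of $\nabla^jG$ gives $c_j\le\alpha b_{j+1}$ for $j\le k$.

Fix $j\le k$. Let $p$ be the Appell polynomial of the tensor $E\nabla^jG(X)$ with respect to $X$, and put $P_i=(\tau^i/i!)^{1/2}\nabla^ip(X)$. Then $P_j=EG_j$. For $i<j$ we have $EP_i=0$, and (1) gives $\|P_i\|_2\le\alpha^{j-i}a_j$.

The Hermite polynomials provide a polynomial $\tilde p$ of degree at most $j$ with $E\tilde p(x+\sqrt\tau Z'')=p(x)$. Orthogonality and (3) give
$$
0=E[g(Y)\tilde p(Y)]=a_j^2+\sum_{i<j}E\langle G_i-EG_i,P_i\rangle .
$$
Therefore $a_j\le\sum_{i<j}\alpha^{j-i}c_i$, and
$$
b_j\le a_j+c_j\le S_j:=\sum_{i\le j}\alpha^{j-i}c_i .
$$

Set $S_{-1}=0$ and $S_{k+1}=1$. For $0\le j\le k$ we have
$$
S_j=\alpha S_{j-1}+c_j\le\alpha S_{j-1}+\alpha S_{j+1}.
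$$
Since $\alpha\le1/2$, induction on $j$ gives $S_j\le2\alpha S_{j+1}$. Thus $\operatorname{sd}G(X)=c_0=S_0\le(2\alpha)^{k+1}$. ∎

*Proof of Lemma* 4. Let $\pi$ be the law of $\theta$. On the simplex of laws on its support, define $\Phi(\nu)=\mathsf h(\nu*\gamma_{s^2})-\frac12\mathsf H(\nu)$. Here $\mathsf h$ and $\mathsf H$ are the differential and discrete entropies. If $\pi_U$ is the conditional law of $\theta$ given $U$, then
$$
I(U;\theta+sZ)-\tfrac12I(U;\theta)=\Phi(\pi)-E\Phi(\pi_U).
$$
The function $\Phi$ is continuous. By Carathéodory's theorem the convex hull of its graph is compact, so some finitely valued $U$ maximizes this expression. The maximum is nonnegative, since $U$ may be constant.

Let $\nu$ be a conditional law of positive weight, and let $g$ have mean zero under $\nu$. Split $\nu$ equally into $(1+tg)\nu$ and $(1-tg)\nu$. This changes the expression by a positive multiple of
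$$
\frac{t^2}2\Big\{\operatorname{Var}_\nu E_\nu[g\mid\theta+sZ]-\frac12\operatorname{Var}_\nu g\Big\}+o(t^2).
$$
Maximality gives (19) for $\nu$, so $\nu$ is $s$-regular. ∎

*Proof of Lemma* 5. Let $A=X'+\sqrt vZ_1$ and $B=X-X'+\sqrt hZ_2$, with new independent standard normal vectors. Then $A+B$ is $X$ plus independent noise of variance $v+h$, and
$$
I(V;A+B\mid W)\le I(V;A\mid W)+I(V;B\mid A,W).
$$
The last term is at most $\mathsf h(B)-\mathsf h(\sqrt hZ_2)$. The normal law maximizes entropy for a given second moment, so this is at most
$$
\frac n2\log\Big(1+\frac{E|X-X'|^2}{nh}\Big)\le\frac{E|X-X'|^2}{2h}. \qquad ∎
$$

*Proof of Lemma* 6. Let $P$ be the Chebyshev polynomial of degree $K$. Put $x_j=(2K)^jy_j$, so that $|x_j|\le K^{-2j}/(2d)$. Expand
$$
\exp\Big(-\sum_{j\le d}x_jz^{-j}/j\Big)=1+\sum_{l\ge1}c_lz^{-l}.
$$
Let $Q$ be the polynomial part of the product of $P(z)$ and this series.

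By Taylor's theorem and Markov's inequality, the polynomial part of $P(z)z^{-l}$ is bounded by $K^{2l}$ on $[-1,1]$. Hence on this interval
$$
|Q-P|\le\sum_{l\ge1}|c_l|K^{2l}\le e^{1/2}-1<1 .
$$
So $Q$ alternates in sign at the $K+1$ extreme points of $P$, and it has $K$ real roots $w_i\in(-1,1)$.

As $z\to\infty$,
$$
\log\{Q(z)/P(z)\}=-\sum_{j\le d}x_jz^{-j}/j+O(z^{-K-1}).
$$
Thus the $j$th power sum of the roots of $Q$ exceeds that of $P$ by $x_j$ for $j\le d$, and equals it for $d<j\le K$. Take $a_i(y)=w_i/(2K)$ and $p_j=\sum_ia_i(0)^j$. ∎
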